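\documentclass[11pt]{amsart}
\usepackage[margin=1.3in]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\F}{\mathbf{F}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\Q}{\mathbf{Q}}
\newcommand{\C}{\mathbf{C}}
\newcommand{\PP}{\mathbf{P}}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Spec}{Spec}

\title{Large orbits on K3 surfaces over finite fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the action of the three natural involutions on the $\F_q$-points of a surface of degree $(2,2,2)$ in $(\PP^1)^3$. When the surface is smooth and non-degenerate and has a non-isotrivial coordinate fibration, we show that one orbit contains almost all points, uniformly as the characteristic grows. We also determine the large orbits on the Markoff-type surfaces $x^2+y^2+z^2+x^2y^2z^2=kxyz$, proving a conjecture of Fuchs, Litman, Silverman and Tran in large characteristic. The proofs decompose a set into arithmetic progressions along elliptic fibers and apply the Weil bound. The long progressions that this requires are found using Hecke operators and exponential sums.
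\end{abstract}
\maketitle

\section{Introduction}
Bourgain, Gamburd and Sarnak showed that almost all solutions of the Markoff equation modulo a large prime lie in one orbit of its symmetry group \cite{BGS}. Fuchs, Litman, Silverman and Tran asked whether the same is true for K3 surfaces with three involutions \cite{FLST}. They gave numerical evidence for the surfaces
\begin{equation}\label{eq:Wk}
W_k:\quad x^2+y^2+z^2+x^2y^2z^2=kxyz,
\end{equation}
together with an example where the strategy of \cite{BGS} breaks down. Their conjecture on the large orbits of $W_k$ is recorded as Conjecture 1 in \cite{OD}. We know of no earlier result giving an orbit of positive density, for all large primes, on any of these K3 surfaces.

In this paper we prove that the large orbit exists. One step of the proof parallels He's method for Markov chains with deterministic jumps \cite{He}. He cuts a set into maximal arithmetic progressions. If there are many, their endpoints give many boundary edges. If there are few, they are long, and the Weil bound shows that the set cannot be nearly invariant under a second map. We use a similar dichotomy with progressions on the elliptic fibers of a surface.

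\subsection{Main results}
A \emph{Wehler surface} is a hypersurface $W\subseteq(\PP^1)^3$ of degree $(2,2,2)$. It is \emph{non-degenerate} if its three projections to $\PP^1\times\PP^1$ are finite. These projections are then double covers. Let $\sigma_i$ be the covering involution that changes the $i$th coordinate, and let $G=\langle\sigma_1,\sigma_2,\sigma_3\rangle$. The fibers of the coordinate maps $f_i:W\to\PP^1$ have arithmetic genus one. A family of genus one curves is \emph{non-isotrivial} if its general member is smooth and its $j$-invariant is not constant. Throughout, $q$ is a power of a prime $p$.

\begin{theorem}\label{thm:smooth}
For every $\varepsilon>0$ there is a $p_0$ with the following property. Let $p\geq p_0$, and let $W$ be a smooth non-degenerate Wehler surface over $\F_q$ for which at least one $f_i$ is non-isotrivial. Then $G$ has an orbit of size at least $(1-\varepsilon)|W(\F_q)|$ on $W(\F_q)$.
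\end{theorem}

The surfaces $W_k$ are singular and have extra symmetries. Let $\widehat G$ be generated by $G$, the permutations of the coordinates, and the maps $(x,-y,-z)$ and $(x,y^{-1},z^{-1})$. Note that $|W_k(\F_q)|=q^2+O(q^{3/2})$.

\begin{theorem}\label{thm:Wk}
For every $\varepsilon>0$ there is a $p_0$ such that the following holds for $p\geq p_0$ and all $k\in\F_q^\times$.
\begin{enumerate}
\item[(a)] If $k^4=256$ and $q\equiv1\pmod 8$, then $\widehat G$ has two orbits on $W_k(\F_q)$ of size at least $(\frac12-\varepsilon)q^2$ each.
\item[(b)] In all other cases, $\widehat G$ has an orbit of size at least $(1-\varepsilon)q^2$.
\end{enumerate}
\end{theorem}

\begin{remark}
This is the conjecture of \cite{FLST,OD} for fields whose characteristic tends to infinity, and in particular for prime fields. The formulation in \cite{OD} also allows $q\to\infty$ with $p$ fixed, which we do not treat. We also give no rate for the proportion of points outside the large orbits.
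\end{remark}

Both theorems follow from an isoperimetric inequality. To state it, let $K\subseteq\C$ be a finitely generated field, and spread out the given varieties and maps over a finitely generated ring $R$ with fraction field $K$. A statement holds \emph{for all good specializations} if there is a non-zero $r\in R$ such that it holds after every homomorphism $R[1/r]\to\F_q$. For $K=\Q$ this means for all large $p$. A \emph{translation} along a genus one fibration is an automorphism acting on the generic fiber by a point of its Jacobian.

\begin{theorem}\label{thm:main}
Let $X$ be a smooth projective surface over $K$ with two distinct genus one fibrations $f_1,f_2:X\to\PP^1$, and let $\tau_i$ be a translation of infinite order along $f_i$. Let $D$ be the union of the curves contracted by both fibrations. Suppose that $f_1$ is non-isotrivial and that $(X\setminus D)_\C$ has no non-trivial connected finite \'etale cover.

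Then there is a $c>0$ such that, for each $\varepsilon>0$ and all good specializations, every $S\subseteq X(\F_q)$ of density between $\varepsilon$ and $1-\varepsilon$ satisfies
\[
e(S,S^c):=|\{(x,i)\mid x\in S,\ \tau_i(x)\notin S\}|\geq cq.
\]
In particular, for each $\varepsilon>0$ and all good specializations, $\langle\tau_1,\tau_2\rangle$ has an orbit of density at least $1-\varepsilon$.
\end{theorem}

The main difficulty is that the cycles of $\tau_1$ might all be short. A degree count only shows that most of them have length at least about $q^{1/3}$, whereas a fiber has about $q$ points. Our main technical result supplies many fibers with boundedly many cycles.

\begin{theorem}\label{thm:index}
Let $E\to U$ be a non-isotrivial family of elliptic curves over an open subset $U\subseteq\mathbf A^1_K$, and let $P$ be a section of infinite order. There are $N\geq 1$ and $\delta>0$ such that, for all good specializations, the index of $\langle P_t\rangle$ in $E_t(\F_q)$ divides $N$ for at least $\delta q$ values $t\in U(\F_q)$.
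\end{theorem}

Primes up to $q^{1/4-\eta}$ can be removed from the index by the Weil bound, and primes above $q^{2/3+\eta}$ by the degree count. We cannot control the primes in between, so we look for fibers whose order has no prime factor in that range. A sieve argument shows that a positive proportion of the integers in $(q,q+\sqrt q]$ have this property. An argument with Hecke operators then shows that these integers occur as $|E_t(\F_q)|$ for a positive proportion of $t$.

\begin{remark}
Suppose in Theorem \ref{thm:main} that $K=\Q$ and that there is a map $\PP^1\to X$ over $\Q$ on which $f_1$ is not constant. Apply Theorem \ref{thm:index} to the family pulled back to this line. The $\tau_1$-orbits of its $\F_p$-points then fill a positive proportion of $X(\F_p)$, so they meet the large orbit. Hence all but $o(p^2)$ points of $X(\F_p)$ are reductions of rational points.
\end{remark}

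\subsection{Related work}
For the Markoff surface, Chen combined \cite{BGS} with a divisibility theorem to prove transitivity on the non-zero solutions for all large primes \cite{Ch1}. Kingsbury-Neuschotz \cite{KN} and Chen \cite{Ch2} have recently treated more general cubic surfaces. In these works the fibers are conics, whose groups have order $p\pm1$, and so generators can be detected by a sieve over the divisors of two fixed integers. On a K3 surface the order of the group changes from fiber to fiber. It is proved in \cite{FLST} that any two fibers of a non-degenerate Wehler surface are linked by a third when $p>100$, but this does not control the orbits inside a fiber. O'Dorney \cite{OD} found the double cover that splits $W_4(\F_q)$ into two invariant halves when $q\equiv1\pmod8$. We use his cover and his theorem.

Moving between fibrations is the basis of \cite{BGS}, and of Cantat's work on complex K3 surfaces \cite{Ca}. Our use of point counts on a variety of paths is in the spirit of Tao's algebraic regularity lemma \cite{Tao}.

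Theorem \ref{thm:index} is related to the Lang--Trotter conjecture on primitive points \cite{LT}, and the division of primes into ranges follows Gupta and Murty \cite{GM}. Hall and Voloch \cite{HV} study a function field version in which the constant field is fixed and the degree of the place grows. Here all places have degree one.

Section \ref{sec:sieve} uses Chebyshev's method for large prime factors in short intervals, as developed by Ramachandra \cite{Ra}, Baker and Harman \cite{BH} and others. The exponent $3/5$ in Lemma \ref{lem:cheb} is known from that literature; see \cite[Chapter 6]{Ha}. We give a full argument because we must also control the cofactor and the residue class. In Section \ref{sec:traces}, the use of the congruence subgroup property comes from work of Serre, Thompson and Berger on Hecke operators for non-congruence subgroups \cite{Be}. The averaging over primes is modeled on K\'atai's orthogonality criterion \cite{Ka}.

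\subsection{Outline}
Section \ref{sec:wehler} contains the facts we need about Wehler surfaces. Section \ref{sec:sieve} finds integers with the required factorization, and Section \ref{sec:traces} realizes them as orders of fibers. Theorem \ref{thm:index} is proved in Section \ref{sec:index}, and the other three theorems in Section \ref{sec:orbits}.

\subsection{Notation}
We write $e(u)=\exp(2\pi iu)$, and $m\sim M$ for $M<m\leq2M$. The letter $\ell$ denotes a prime. Outside Section \ref{sec:sieve}, $o(1)$ denotes a quantity which, for each $\varepsilon>0$, has absolute value at most $\varepsilon$ for all good specializations. Implied constants do not depend on the specialization. We use freely that geometric irreducibility of a variety, or of the generic fiber of a map, passes to all good specializations.

\section{Wehler surfaces}\label{sec:wehler}
In this section the ground field has characteristic zero.

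\subsection{Surfaces with few nodes}
Let $W$ be a non-degenerate Wehler surface whose only singularities are $n$ nodes, and let $W^{\rm sm}$ be its smooth locus. Its minimal resolution $X$ is a K3 surface on which $G$ acts, and the $f_i$ are distinct genus one fibrations of $X$. By non-degeneracy, the curves contracted by two of them are exactly the exceptional curves.

\begin{lemma}\label{lem:translation}
For $\{i,j,k\}=\{1,2,3\}$, the map $\tau_i=\sigma_j\sigma_k$ is a translation of infinite order along $f_i$.
\end{lemma}
\begin{proof}
On a smooth fiber of $f_i$, both $\sigma_j$ and $\sigma_k$ are involutions with quotient $\PP^1$, so their product is a translation. The fiber classes $F_1,F_2,F_3$ are linearly independent. We have $\sigma_j^*F_j=-F_j+2F_i+2F_k$, while $\sigma_j^*$ fixes $F_i$ and $F_k$. Thus, modulo $F_i$, the map $\sigma_j^*\sigma_k^*$ sends $F_j$ to $-F_j+2F_k$ and $F_k$ to $-2F_j+3F_k$. This is a non-trivial unipotent matrix.
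\end{proof}

\begin{lemma}\label{lem:cover}
Suppose that $n<16$, and let $W'\to W$ be a connected normal cover of degree $d$ over $\C$ which is \'etale over $W^{\rm sm}$. Then $W'$ is a K3 surface with $n'$ nodes, where $d(16-n)=16-n'$. In particular, $d=1$ if $n\leq7$.
\end{lemma}
\begin{proof}
The local fundamental group of a node has order two, so the points above a node are nodes or smooth points. The surface $W'$ has trivial canonical bundle. It is therefore abelian, or a K3 surface with nodes. The Euler characteristic in which each node counts $1/2$ is multiplied by $d$ in the cover. It is zero for an abelian surface, and it is $24-2n+n/2=\frac32(16-n)$ for a K3 surface with $n$ nodes.
\end{proof}

\subsection{The surfaces \texorpdfstring{$W_k$}{Wk}}
\begin{lemma}\label{lem:Wk}
For $k\neq0$, the surface $W_k$ is non-degenerate and each $f_i$ is non-isotrivial. Its singularities are four nodes if $k^4\neq256$, and eight nodes if $k=4$.
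\end{lemma}
\begin{proof}
As a quadratic in $x$, equation \eqref{eq:Wk} has coefficients $1+y^2z^2$, $-kyz$ and $y^2+z^2$. These have no common zero as forms on $\PP^1\times\PP^1$, which gives non-degeneracy. The fiber over $x$ is isomorphic to $v^2=-(y^4+sy^2+1)$ with $s=x^2+x^{-2}-k^2/4$. Its $j$-invariant $16(s^2+12)^3/(s^2-4)^2$ is not constant.

Every point of $W_k$ can be made affine by inverting two coordinates, since $(\infty,0,0)\notin W_k$. At an affine singular point put $u=xyz$. The derivatives give $2x^2=2y^2=2z^2=ku-2u^2$, and then \eqref{eq:Wk} gives $x^2=u^2$. So either the point is the origin, or $u^4=1$ and $k=4u$. The origin is a node and has four images under the inversions. For $k=4$ there are four more points, $(\pm1,\pm1,\pm1)$ with product $1$. The Hessian at each is four times the identity.
\end{proof}

For $k=4$ we describe O'Dorney's double cover in a form that is defined over every finite field of odd order. Put
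\[
A=y(1-z^2),\qquad B=z(1-y^2),\qquad w=(1+y^2z^2)x-2yz,
\]
so that $W_4$ is given birationally by $w^2=-(A^2+B^2)$. Given constants with $c_1^2+c_2^2=-1$, put $A'=c_1A+c_2B$, $B'=c_2A-c_1B$ and $h=A'+w$. Then $A'^2+B'^2=w^2$ and $\sigma_1^*w=-w$. Hence
\begin{equation}\label{eq:h}
h\cdot\sigma_1^*h=-B'^2,\qquad 2(c_1+ic_2)(A-iB)\,h=(h+iB')^2.
\end{equation}

\begin{lemma}\label{lem:double}
Let $c_1,c_2\in K$ be as above and let $\lambda\in K^\times$. The normalization $X_\lambda$ of $W_4$ in the extension generated by $\sqrt{\lambda h}$ satisfies the hypotheses of Theorem \ref{thm:main}, with two translations that lift elements of $G$.
\end{lemma}
\begin{proof}
By \eqref{eq:h}, over $\C$ we are adjoining $\sqrt{A-iB}$. On $\PP^1\times\PP^1$ the function $A-iB$ has even polar divisor, and its zeros lie in the branch curve of $W_4$. So its divisor on $W_4^{\rm sm}$ is even, and the cover is \'etale there. For general $z$, neither of $A\pm iB$ is a square in $\C(y)$. The cover therefore stays connected over a general fiber of $f_3$, and similarly of $f_2$. Lemma \ref{lem:cover} with $n=8$ and $d=2$ shows that $X_\lambda$ is a smooth K3 surface, and in particular it is simply connected.

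The maps $f_2$ and $f_3$ give non-isotrivial genus one fibrations of $X_\lambda$ with no common contracted curve. Since $X_\lambda$ minus finitely many points is the universal cover of $W_4^{\rm sm}$, each of $\tau_2,\tau_3$ has two lifts over $\overline K$. They differ by the covering involution, which is central. The two lifts thus have the same square, which is defined over $K$ and is a translation of infinite order.
\end{proof}

\section{Finding group orders with exponential sum bounds}\label{sec:sieve}
The goal of this section is the following statement about integers.

\begin{proposition}\label{prop:sieve}
There is an absolute constant $\eta>0$ with the following property. For fixed $Q$ and large $x$, every residue class modulo $Q$ contains $\gg_Q\sqrt x$ integers $m\ell\in(x,x+\sqrt x]$ such that $\ell>x^{2/3+\eta}$ is prime and all prime factors of $m$ are at most $x^{1/4-\eta}$.
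\end{proposition}

After dividing out a common factor and halving $\eta$, it suffices to treat a class $n_0$ coprime to $Q$ and an interval $(x,x+y]$, where $y=c\sqrt x$ with $c\in(0,1]$ fixed. Fix a non-zero smooth function $\psi$ supported in $(0,1)$ with $0\leq\psi\leq1$. Define
\[
w(n)=\psi\Big(\frac{n-x}{y}\Big)1_{n\equiv n_0\ (Q)},\qquad A=\frac yQ\int\psi,\qquad A_d=\sum_{d\mid n}w(n).
\]
If $(d,Q)=1$, write $A_d=A/d+r_d$. Otherwise $A_d=0$, and we put $r_d=0$.

We use a theorem of Robert and Sargos \cite[Theorem 1]{RS}. In the case we need, it states that for $F\geq1$ and coefficients bounded by $1$,
\begin{multline}\label{eq:RS}
\sum_{h\sim H}\sum_{n\sim N}\sum_{m\sim M}a_{h,n}b_m\,e\Big(F\frac{h/H}{(m/M)(n/N)}\Big)\\
\ll_\varepsilon(HNM)^{1+\varepsilon}\Big(\Big(\frac F{HNM^2}\Big)^{1/4}+\frac1{(HN)^{1/4}}+\frac1{M^{1/2}}+\frac1{F^{1/2}}\Big).
\end{multline}

\begin{lemma}\label{lem:bilinear}
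For each $\eta>0$ there is an $\eta'>0$ such that the following holds. Let $I$ be an interval, let $|\alpha_m|,|\beta_n|\leq x^{o(1)}$, and put $L=MN/\sqrt x$. Then
\[
\sum_{m\sim M,\ n\sim N,\ mn\in I}\alpha_m\beta_nr_{mn}\ll yx^{-\eta'}
\]
in each of the following cases:
\begin{enumerate}
\item[(a)] $MN\leq x^{1/2-\eta}$;
\item[(b)] $M\leq x^{1/4-\eta}$, $MN\leq x^{3/4-\eta}$, and $\beta_n=1$ or $\beta_n=\log n$;
\item[(c)] $M\geq x^\eta\max(1,L)^2$ and $N\geq x^\eta\max(1,L)^3$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $\varepsilon$ be small compared with $\eta$. For $d\asymp MN$ coprime to $Q$, with inverse $\bar d$ modulo $Q$, Poisson summation gives
\[
r_d=\frac1{dQ}\int\psi\Big(\frac{u-x}y\Big)\sum_{0<|h|\leq x^\varepsilon L}e\Big(\frac{hn_0\bar d}Q-\frac{hu}{dQ}\Big)\,du+O(x^{-10}).
\]
In case (a) the sum over $h$ is empty. Otherwise, split $h$, $m$ and $n$ into residue classes modulo $Q$, and split $h$ into dyadic ranges. It then suffices to save a power of $x$ in
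\[
\Sigma=\frac1{MN}\sum_{h\sim H}\sum_{m,n}\alpha_m\beta_n\frac{MN}{mn}\,e\Big(\frac{hu}{Qmn}\Big),
\]
where $H\leq x^\varepsilon L$, $u\asymp x$, and each variable lies in a fixed class. The phase has size $F\asymp Hx/MN\ll x^{1/2+\varepsilon}$.

In case (b), van der Corput's second derivative test \cite[Chapter 8]{IK} and partial summation bound the sum over $n$ by $x^{o(1)}(F^{1/2}+NF^{-1/2})$. Therefore
\[
\Sigma\ll x^{2\varepsilon}\big(Mx^{-1/4}+MNx^{-3/4}\big).
\]
In case (c), remove the condition $mn\in I$ by Perron's formula, at the cost of a logarithm. Then \eqref{eq:RS} gives
\[
\Sigma\ll x^{3\varepsilon}\big((L^2/M)^{1/4}+(L^3/N)^{1/4}+(L^2/M)^{1/2}+MNx^{-3/4}\big).
\]
The hypotheses imply $MN\geq L^5$, so $MN\leq x^{5/8}$ and every term is small.
\end{proof}

\begin{lemma}\label{lem:cheb}
For small fixed $\eta>0$,
\[
\sum_{\ell>x^{3/5-\eta}}A_\ell\log\ell=\Big(\frac25+\eta+o(1)\Big)A\log x.
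\]
\end{lemma}
\begin{proof}
We have $\sum_d\Lambda(d)A_d=\sum_nw(n)\log n=(1+o(1))A\log x$. We claim that the terms $d\leq x^{3/5-\eta}$ contribute $(\frac35-\eta+o(1))A\log x$. By Mertens' estimate, it suffices to save a power of $x$ in $\sum\Lambda(d)r_d$ on each dyadic range $d\sim Z$.

For $Z\leq x^{1/2-\eta}$ this is Lemma \ref{lem:bilinear}(a). For larger $Z$, apply Vaughan's identity \cite[Chapter 13]{IK} with both parameters equal to $Z^{1/3}$. This gives sums of type (b) with $M\ll Z^{1/3}\leq x^{1/5}$, and bilinear sums in which both variables are $\gg Z^{1/3}$. In the latter we may assume that $M\gg Z^{1/3}$ and $N\gg Z^{1/2}$. Then
\[
M/L^2\gg xZ^{-5/3}\geq x^{5\eta/3},\qquad N/L^3\gg x^{3/2}Z^{-5/2}\geq x^{5\eta/2},
\]
so (c) applies. This proves the claim.

It remains to discard the prime powers $d=\ell^j>x^{3/5-\eta}$ with $j\geq2$. Each has $A_d\leq1$, and only $O(x^{1/3}\log x)$ of them have $d\leq 2x$ and $\ell\leq(2x)^{1/3}$. The others divide integers $m\ell^2\in(x,x+y]$ with $m\ll x^{1/3}$, and each $m$ allows $O(1)$ values of $\ell$. The total contribution is $O(x^{1/3}\log^2x)$.
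\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:sieve}]
The sum in Lemma \ref{lem:cheb} counts integers $m\ell$ with weight $w(m\ell)\log\ell$. Let $\Sigma_1$ be the part with $\ell\leq x^{2/3+\eta}$. Let $\Sigma_2$ be the part where $\ell>x^{2/3+\eta}$ and $m$ has a prime factor greater than $x^{1/4-\eta}$. We show that these two parts do not exhaust the sum.

Selberg's sieve \cite[Chapter 6]{IK} provides weights $\lambda_d$, supported on $d\leq D$ coprime to $Q$, such that $\lambda_1=1$, $|\lambda_d|\leq3^{\omega(d)}$, $\sum_{d\mid k}\lambda_d\geq0$ for all $k$, and
\[
\sum_d\frac{\lambda_d}d\leq\frac{Q}{\varphi(Q)}\frac2{\log D}.
\]

For $\Sigma_1$, take $D=x^{1/4-\eta}$ and consider $\ell\sim x^\theta$. By Lemma \ref{lem:bilinear}(b),
\[
\sum_{\ell\sim x^\theta}A_\ell\leq\sum_d\lambda_d\sum_{k\sim x^\theta,\ d\mid k}A_k\leq(2+o(1))\frac{A\log2}{\log D}.
\]
Multiplying by $\theta\log x+O(1)$ and summing over the dyadic ranges gives
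\[
\frac{\Sigma_1}{A\log x}\leq\int_{3/5}^{2/3}8\theta\,d\theta+O(\eta)+o(1)=\frac{76}{225}+O(\eta)+o(1).
\]

For $\Sigma_2$, consider $m\sim x^\mu$, where $1/4-\eta\leq\mu\leq1/3$, and take $D=x^{1/2-2\mu/3-\eta}$. Let $\mathcal M$ be the set of $m\sim x^\mu$ which are coprime to $Q$ and have a prime factor greater than $x^{1/4-\eta}$. That factor is unique, and Mertens' estimate gives
\[
\sum_{m\in\mathcal M}\frac1m=\frac{\varphi(Q)}Q\log2\,\big(\log4\mu+O(\eta)+o(1)\big).
\]
Sieving the variable $\ell$, we have
\[
\sum_{m\in\mathcal M}\sum_{\ell>x^{2/3+\eta}}w(m\ell)\leq\sum_{m\in\mathcal M}\sum_d\lambda_dA_{dm}
\leq\frac{2A\log2}{\log D}\big(\log4\mu+O(\eta)+o(1)\big),
\]
provided that the remainders $r_{dm}$ are negligible. To check this, let $d\sim x^\nu$. If $\mu+\nu\leq1/2-\eta$, use Lemma \ref{lem:bilinear}(a). Otherwise $\nu\geq1/6-\eta$, and $L=x^{\mu+\nu-1/2}$ satisfies
\[
x^\nu/L^2\geq x^{1/2-4\mu/3}\geq x^{1/18},\qquad x^\mu/L^3\geq x^{3\eta}.
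\]
So (c) applies with $M=x^\nu$ and $N=x^\mu$.

Here $\log\ell=(1-\mu)\log x+O(1)$. Summing over the dyadic ranges, we obtain
\[
\frac{\Sigma_2}{A\log x}\leq\int_{1/4}^{1/3}\frac{12(1-\mu)}{3-4\mu}\log4\mu\,d\mu+O(\eta)+o(1).
\]
The fraction in the integrand is increasing and equals $24/5$ at $\mu=1/3$. The integral is therefore at most $\frac85\log\frac43-\frac25$. Finally,
\[
\frac{76}{225}+\frac85\log\frac43-\frac25=0.39806\ldots<\frac25,
\]
and the constants in $O(\eta)$ are absolute. For a small absolute $\eta$, the remaining part of the sum is thus $\gg A\log x$. Each integer contributes at most $\log2x$ to it, and the proposition follows.
\end{proof}

\section{Frobenius traces in a family}\label{sec:traces}
Let $E\to U$ be as in Theorem \ref{thm:index}, and write $a(t)=q+1-|E_t(\F_q)|$. We show that, within a suitable residue class, the traces $a(t)$ cannot avoid any set of positive density.

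\begin{proposition}\label{prop:traces}
There is a modulus $Q$ such that for each $\delta>0$ there is a $\delta'>0$ with the following property. For all good specializations there is a class $a_0$ modulo $Q$ such that, if $\mathcal A$ is any set of at least $\delta\sqrt q$ integers $a\equiv a_0\pmod Q$ with $|a|\leq\sqrt q$, then $a(t)\in\mathcal A$ for at least $\delta'q$ values $t\in U(\F_q)$.
\end{proposition}

\subsection{Hecke correspondences}
We first work over $\C$. The monodromy group $\Delta$ of the family has finite index in $\SL_2(\Z)$, because $j$ is not constant. Fix $M\geq3$ such that the closure of $\Delta$ in $\SL_2(\widehat\Z)$ contains the principal congruence subgroup $\Gamma(M)$.

Let $B$ be any component of the curve of pairs $(t,b)$, where $t\in U$ and $b$ is a basis of $E_t[M]$. It maps to a component $Y\cong\Gamma(M)\backslash\mathbf H$ of the modular curve of full level $M$. The image $\Delta'$ of $\pi_1(B)$ in $\pi_1(Y)=\Gamma(M)$ is a conjugate of $\Delta\cap\Gamma(M)$. By the choice of $M$,
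\begin{equation}\label{eq:dense}
\text{every congruence subgroup of $\Gamma(M)$ is transitive on $\Gamma(M)/\Delta'$.}
\end{equation}

For squarefree $n\equiv1\pmod M$, let $Y_n$ parametrize a point $(E,b)\in Y$ together with a cyclic subgroup $C\subseteq E$ of order $n$. It has two \'etale maps $\alpha,\beta:Y_n\to Y$, given by $(E,b)$ and $(E/C,b)$. Passing to the dual isogeny exchanges them. We have $\pi_1(Y_n)=\Gamma_n:=\Gamma(M)\cap\Gamma_0(n)$. On this group $\alpha$ induces the inclusion and $\beta$ induces $\gamma\mapsto g_n\gamma g_n^{-1}$, where $g_n=\operatorname{diag}(n,1)$.

\begin{lemma}\label{lem:hecke}
Let $n$ be a prime or a product of two distinct primes, and suppose that its prime factors are sufficiently large and congruent to $1$ modulo $M$. Then the curve $B\times_{Y,\alpha}Y_n\times_{\beta,Y}B$ is irreducible.
\end{lemma}
\begin{proof}
The map $B\to Y$ is a finite \'etale cover outside a finite set $\Sigma\subseteq Y$. Let $\Omega$ be a fiber and let $H$ be the monodromy group. Let $I\subseteq H$ be the normal subgroup generated by the local monodromies at $\Sigma$. There is a surjection $\rho:\Gamma(M)\to H/I$, and $\Omega/I=\Gamma(M)/\Delta'$. Let $H_n\subseteq H\times H$ be the image of the fundamental group of $Y_n\setminus(\alpha^{-1}\Sigma\cup\beta^{-1}\Sigma)$. We must show that $H_n$ is transitive on $\Omega\times\Omega$.

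First, both projections of $H_n$ are onto. Indeed, $n$ is coprime to $|H|$, and $\SL_2(\Z/n)$ is generated by elements of order dividing $n$. So the kernel of $\pi_1(Y\setminus\Sigma)\to H$ surjects onto $\SL_2(\Z/n)$, and is transitive on the fibers of $\alpha$. The same holds for $\beta$ by symmetry.

Second, $H_n$ contains $I\times I$. A point $s\in\Sigma$ has more than $n$ preimages under $\alpha$. Only $O(\sqrt n)$ of them lie in $\beta^{-1}\Sigma$, because the isogenies between two fixed complex elliptic curves form a lattice of rank at most two, on which the degree is a positive definite quadratic form. A loop around any other preimage acts as $(\iota,1)$, where $\iota$ is a local monodromy at $s$. Conjugating and using the first step, we get $I\times1\subseteq H_n$. Similarly $1\times I\subseteq H_n$.

It remains to prove transitivity on $(\Omega/I)^2$. The image of $H_n$ in $(H/I)^2$ consists of the pairs $(\rho(\gamma),\rho(g_n\gamma g_n^{-1}))$ with $\gamma\in\Gamma_n$. By Goursat's lemma, there are a finite group $H'$ and surjections $\rho_1,\rho_2:\Gamma(M)\to H'$ such that this image contains $\rho(\ker\rho_1)\times1$ and
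\begin{equation}\label{eq:goursat}
\rho_1(\gamma)=\rho_2(g_n\gamma g_n^{-1})\qquad(\gamma\in\Gamma_n).
\end{equation}
By \eqref{eq:dense} and the first step, it suffices to show that $\ker\rho_1$ is a congruence subgroup.

Write $n=\ell n'$. Let $\Lambda\subseteq\SL_2(\Z[1/\ell])$ consist of the matrices which are the identity modulo $M$ and upper triangular modulo $n'$. Put $\Lambda_0=\Lambda\cap\SL_2(\Z)$. The group $\Lambda$ is dense in $\SL_2(\Q_\ell)$, so its action on the Bruhat--Tits tree gives
\[
\Lambda=\Lambda_0*_{\Gamma_n}g_\ell^{-1}\Lambda_0g_\ell;
\]
see \cite[II.1.4]{Trees}. By \eqref{eq:goursat}, the map $\rho_1$ on the first factor and the map $\gamma\mapsto\rho_2(g_n\gamma g_n^{-1})$ on the second define a homomorphism $\Lambda\to H'$. Every finite index subgroup of $\SL_2(\Z[1/\ell])$ contains a principal congruence subgroup \cite{Se}. Applying this to the kernel completes the proof.
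\end{proof}

\subsection{Counting curves with a given trace}
Now take a good specialization. Choose $t_0\in U(\F_q)$ and a basis $b_0$ of $E_{t_0}[M](\overline\F_q)$, and let $\phi\in\GL_2(\Z/M)$ be the matrix of Frobenius in this basis. Let $B$ and $Y$ be the geometric components determined by $(t_0,b_0)$. Twisting by $\phi$ gives forms of $B$, $Y$ and $Y_n$ over $\F_q$, compatible with all the maps above.

Let $\mathcal Y$ be the set of rational points of the twist of $Y$. Its elements are the isomorphism classes of pairs $(E,b)$, where $E$ is an elliptic curve over $\F_q$ and $b$ is a basis of $E[M]$ with Frobenius matrix $\phi$ and the same Weil pairing as $b_0$. For $y\in\mathcal Y$, let $a(y)$ be the trace of $E$, and let $\nu(y)$ be the number of rational points of the twist of $B$ above $y$. The function $\nu$ is bounded. Write $\langle u,v\rangle=q^{-1}\sum_{y\in\mathcal Y}u(y)v(y)$.

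\begin{lemma}\label{lem:transfer}
Uniformly over functions $g:\mathcal Y\to[0,1]$ that depend only on the trace, $\langle\nu,g\rangle=\langle1,g\rangle+o(1)$.
\end{lemma}
\begin{proof}
Define $T_nu(E,b)=\sum_Cu(E/C,b)$, summing over the Frobenius-stable cyclic subgroups of order $n$. For $n\equiv1\pmod M$ this operator is self-adjoint, and $T_\ell T_{\ell'}=T_{\ell\ell'}$ for $\ell\neq\ell'$. Fix $J$ distinct large primes $\ell_j\equiv1\pmod M$, and put $T=J^{-1}\sum_jT_{\ell_j}$.

Let $u$ be $1$ or $\nu$. For $i\neq j$, both $q\langle T_{\ell_i}u,T_{\ell_j}u\rangle$ and $q\langle T_{\ell_i}u,1\rangle$ count rational points on a twist of a curve from Lemma \ref{lem:hecke}, or of a curve dominated by one. By the Weil bound, these inner products are $1+o(1)$. The curve $Y_\ell\times_{\alpha,Y,\alpha}Y_\ell$ has two components, since $\SL_2(\F_\ell)$ is doubly transitive on $\PP^1(\F_\ell)$. Hence $\|T_{\ell_i}u\|^2\leq(2+o(1))\|u\|_\infty^2$. Expanding the square gives
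\[
\|Tu-1\|^2\ll J^{-1}+o(1).
\]
Isogenous curves have the same trace, so $Tg=g\cdot T1$. Therefore
\[
\langle\nu,g\rangle-\langle1,g\rangle=\langle\nu,g(1-T1)\rangle+\langle T\nu-1,g\rangle\ll J^{-1/2}+o(1).
\]
The implied constant does not depend on $J$, and $J$ is arbitrary.
\end{proof}

\begin{lemma}\label{lem:classnumber}
There is a class $a_0$ modulo $M^3$ with the following property. For each $\delta>0$, all but $(\delta+o(1))\sqrt q$ of the integers $a\equiv a_0$ with $|a|\leq\sqrt q$ are the trace of $\gg_\delta\sqrt q$ points of $\mathcal Y$.
\end{lemma}
\begin{proof}
Lift $\phi$ to a matrix $\Phi$ over $\prod_{\ell\mid M}\Z_\ell$ of determinant $q$. We may assume that $\Phi$ is not scalar modulo $\ell M$ at any $\ell\mid M$, by multiplying that component by $\left(\begin{smallmatrix}1&M\\0&1\end{smallmatrix}\right)$ if necessary. Then $\Phi=u+m\Psi$, where $u\in\Z$, $m\mid M$, and $\Psi$ is non-scalar modulo each $\ell\mid M$. Take $a_0\equiv\operatorname{tr}\Phi\pmod{M^3}$.

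Let $a\equiv a_0$ with $|a|\leq\sqrt q$. Discarding $o(\sqrt q)$ values, we assume that $p\nmid a$. Let $\xi$ satisfy $\xi^2-a\xi+q=0$, and put $\omega=(\xi-u)/m$. The trace and norm of $\omega$ are integers, congruent modulo $M$ to the trace and determinant of $\Psi$. So $\Z[\omega]$ is an imaginary quadratic order, of discriminant $d=(a^2-4q)/m^2$. There are $h(d)$ elliptic curves over $\F_q$ with trace $a$ and endomorphism ring $\Z[\omega]$, and the class group permutes them simply transitively \cite[Chapter 4]{Wa}.

On such a curve, $\omega$ is non-scalar on $E[\ell]$ for each $\ell\mid M$, since otherwise some $(\omega-c)/\ell$ would be an endomorphism. Both $\omega|_{E[M]}$ and $\Psi$ are therefore conjugate modulo $M$ to the same companion matrix. Thus $E[M]$ has a basis with Frobenius matrix $\phi$.

We must also prescribe the Weil pairing. An imaginary quadratic field has $O(\log q)$ integers of norm $q$, so it arises from $O(\log q)$ values of $a$. We may therefore assume that $\Q(\omega)$ is not contained in the $M$th cyclotomic field. Then each class in $(\Z/M)^\times$ contains a prime $\ell\nmid pd$ which splits in $\Q(\omega)$. An ideal of norm $\ell$ permutes our curves, preserves the Frobenius matrix of a basis, and raises its pairing to the power $\ell$. Every primitive value of the pairing is thus available on equally many curves. It follows that $a$ is the trace of at least
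\[
h(d)/\varphi(M)\gg\sqrt q\,L(1,\chi_d)
\]
points of $\mathcal Y$, where $\chi_d$ is the Kronecker symbol.

Put $z=(\log4q)^{10}$. By \cite[Proposition 2.2]{GS}, all but $O(q^{1/4})$ primitive characters of conductor at most $4q$ satisfy $L(1,\chi)\asymp\prod_{\ell\leq z}(1-\chi(\ell)/\ell)^{-1}$. The primes above $z$ that divide $d$ change the Euler product by a bounded factor. Outside $O(q^{1/4}\log q)$ values of $a$, we therefore have
\[
\log L(1,\chi_d)=\sum_{\ell\leq z,\ \ell\nmid 2p}\frac1\ell\Big(\frac{a^2-4q}\ell\Big)+O(1).
\]
Each Legendre symbol here sums to $-1$ over a full period in $a$. The mean square of the sum over all $|a|\leq\sqrt q$ is consequently $O(1+z^2/\sqrt q)=O(1)$. Chebyshev's inequality finishes the proof.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:traces}]
Take $Q=M^3$, and let $g$ be the indicator of $a(y)\in\mathcal A$. Lemma \ref{lem:classnumber}, applied with $\delta/2$, gives $\langle1,g\rangle\gg_\delta1$. By Lemma \ref{lem:transfer}, $\langle\nu,g\rangle\gg_\delta1$. Now $q\langle\nu,g\rangle$ counts certain pairs $(t,b)$ with $t\in U(\F_q)$ and $a(t)\in\mathcal A$, and each $t$ occurs at most $|\GL_2(\Z/M)|$ times.
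\end{proof}

\section{Fibers with long progressions}\label{sec:index}
Let $i(t)$ be the index of $\langle P_t\rangle$ in $E_t(\F_q)$. In the next lemma it is important that one set of good specializations works for all $\ell$.

\begin{lemma}\label{lem:kummer}
There are constants $\ell_0$ and $C$ such that the following hold for all good specializations.
\begin{enumerate}
\item[(a)] For every prime $\ell>\ell_0$ with $\ell\neq p$, at most $C(q/\ell^2+\ell\sqrt q)$ values of $t$ have $\ell\mid i(t)$.
\item[(b)] For every $L\geq1$, at most $CL^3$ values of $t$ make the order of $P_t$ at most $L$.
\end{enumerate}
\end{lemma}
\begin{proof}
The set $[\ell]^{-1}(P_t)$ is an affine plane over $\F_\ell$. Let $Z_\ell\to U$ be the finite \'etale cover whose fiber is the set of non-constant affine functions from this plane to $\F_\ell$. Its degree is $\ell(\ell^2-1)$.

We claim that $Z_\ell$ is connected over $\C$ for $\ell>\ell_0$. For large $\ell$, the monodromy on $E[\ell]$ is $\SL_2(\F_\ell)$. Also $P\notin\ell E(\C(t))$ for large $\ell$, as $E(\C(t))$ is finitely generated. The translations in the monodromy group of the plane form an invariant subspace of $\F_\ell^2$. If this subspace were zero, the element above $-1$ would be central. Its unique fixed point would then be fixed by the whole group, making $P$ divisible by $\ell$. So the group is $\F_\ell^2\rtimes\SL_2(\F_\ell)$, and the claim follows.

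Localize $R$, independently of $\ell$, so that it is regular, $E$ and $P$ are defined over $U_R$, and the complement of $U_R$ in $\PP^1_R$ is finite \'etale over $R$. Then $Z_\ell$ is a finite \'etale cover of $U_{R[1/\ell]}$. As the generic characteristic is zero, such a cover is tame along the boundary, and all its geometric fibers over $\Spec R[1/\ell]$ have the same number of components \cite[XIII, \S2]{SGA}. So in each specialization with $p\neq\ell$, the curve $Z_\ell$ is geometrically irreducible, and it has genus $O(\ell^3)$ by the Riemann--Hurwitz formula. The Weil bound gives
\[
|Z_\ell(\F_q)|\leq q+O(\ell^3\sqrt q).
\]

Suppose that $\ell\mid i(t)$. Then some non-zero homomorphism $E_t(\F_q)\to\F_\ell$ kills $P_t$. Let $F$ denote Frobenius. The map $\ell x\mapsto Fx-x$ identifies $E_t(\F_q)/\ell$ with $E_t[\ell]/(F-1)$. We thus obtain a non-zero $F$-invariant linear form $\lambda$ on $E_t[\ell]$ with $\lambda(Fx_0-x_0)=0$, where $\ell x_0=P_t$. The $\ell(\ell-1)$ functions $x\mapsto c\lambda(x-x_0)+c'$ with $c\neq0$ are rational points of $Z_\ell$ above $t$. This proves (a).

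The specialized section still has infinite order. Otherwise it would be divisible by some large $\ell$, and evaluation at a rational division point would disconnect $Z_\ell$. For $m\geq1$, the $m$th division polynomial evaluated at $P$ is therefore a non-zero rational function of $t$, of degree $O(m^2)$. Summing over $m\leq L$ proves (b).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:index}]
Take $Q$ and $a_0$ from Proposition \ref{prop:traces}. Apply Proposition \ref{prop:sieve} with $x=q$ to the class $q+1-a_0$, and discard the $o(\sqrt q)$ multiples of $p$. By Proposition \ref{prop:traces}, there is a $\delta_1>0$ such that at least $\delta_1q$ values of $t$ satisfy
\[
|E_t(\F_q)|=m\ell,\qquad \ell>q^{2/3+\eta},
\]
where $p\nmid m$ and all prime factors of $m$ are at most $q^{1/4-\eta}$.

If $\ell\mid i(t)$, the order of $P_t$ is at most $m\leq2q^{1/3-\eta}$. By Lemma \ref{lem:kummer}(b), this happens for $O(q^{1-3\eta})$ values of $t$. For the others, $i(t)$ divides $m$. By Lemma \ref{lem:kummer}(a), the number of these for which $i(t)$ has a prime factor above $\ell_1\geq\ell_0$ is
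\[
\ll\sum_{\ell_1<\ell'\leq q^{1/4-\eta}}\Big(\frac q{\ell'^2}+\ell'\sqrt q\Big)\ll\frac q{\ell_1}+q^{1-2\eta}.
\]
Fix $\ell_1$ so that these two steps discard at most $\delta_1q/4$ values.

Finally, let $\ell'\leq\ell_1$ be prime and let $s\geq2$. If $\ell'^{2s}\mid i(t)$, then $E_t$ has a rational point of order $\ell'^s$. Each such $j$-invariant other than $0$ and $1728$ gives at least $\varphi(\ell'^s)/2$ rational points on the modular curve $Y_1(\ell'^s)$, which has $q+o(q)$ points. Each $j$-invariant comes from $O(1)$ values of $t$, so there are $O(q/\ell'^s)+o(q)$ such $t$. Fix $s$ so large that this discards at most $\delta_1q/4$ values in total. For the remaining $\delta_1q/2$ values, $i(t)$ divides $N=\prod_{\ell'\leq\ell_1}\ell'^{2s}$.
\end{proof}

\section{Orbit bounds}\label{sec:orbits}
A set with few boundary edges is a union of full progressions on many fibers of $f_1$. The same is true for the fibrations obtained from $f_1$ by applying powers of $\tau_2$. We use the Weil bound to show that a set of intermediate density cannot have this structure for many fibrations at once.

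\subsection{Proof of Theorem \ref{thm:main}}
Write $f=f_1$. Choose an open set $U\subseteq\mathbf A^1$ over which $f$ is smooth, and let $E\to U$ be the Jacobian family. Then $X_U=f^{-1}(U)$ is a torsor under $E$, and $\tau_1$ adds a section $P$ of infinite order. Take $N$ and $\delta$ from Theorem \ref{thm:index}.

\begin{lemma}\label{lem:contracted}
There is an $n_0\geq1$ such that, for $n\geq n_0$, the fibrations $f$ and $f\circ\tau_2^n$ are distinct and every curve contracted by both lies in $D$.
\end{lemma}
\begin{proof}
On the generic fiber of $f_2$, the map $\tau_2^n$ is a translation of infinite order, so it preserves no non-empty finite set. If it preserved the fibration $f$, it would preserve the ramification points of $f$ on this fiber. Hence the two fibrations are distinct, and neither contracts a smooth fiber of the other.

If both contract an irreducible curve $C$, then $C$ and $\tau_2^nC$ are therefore among the finitely many components of singular fibers of $f$. If $C\not\subseteq D$, then $C$ meets the generic fiber of $f_2$, and the curves $\tau_2^nC$ are pairwise distinct. So only finitely many $n$ can occur.
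\end{proof}

Fix $n\geq n_0$ and put $f'=f\circ\tau_2^n$. The family $E$ acts on the fibers of $f'$ by $x\oplus e=\tau_2^{-n}(\tau_2^nx+e)$. Let $Z$ be the variety of tuples $(x_0,e_1,e_2,e_3)$ describing a path
\[
x_1=x_0+Ne_1,\qquad x_2=x_1\oplus Ne_2,\qquad x_3=x_2+Ne_3.
\]
Here $f(x_0)$, $f'(x_1)$ and $f(x_2)$ are required to lie in $U$, and $e_1,e_2,e_3$ lie in the fibers of $E$ above these three points. The variety $Z$ is smooth and geometrically irreducible of dimension five.

\begin{lemma}\label{lem:paths}
The generic fiber of $(x_0,x_3):Z\to X\times X$ is a geometrically irreducible curve.
\end{lemma}
\begin{proof}
Work over $\C$ and fix a general $x_0$. Let $Z_1$, $Z_2$ and $Z_3$ be the smooth irreducible varieties of paths from $x_0$ with one, two and three steps. We must show that $x_3:Z_3\to X$ is dominant with irreducible general fiber.

The map $x_2:Z_2\to X$ factors through $Z_1\times_{\PP^1}X$, where the product is taken over $f'\circ x_1$ and $f'$. Over $U$, the first map is finite \'etale, being a twist of multiplication by $N$. The second is a base change of the non-constant map of curves $f'\circ x_1$. Thus $\C(Z_2)$ is a finite extension of $\C(X)$ which is unramified along every curve not contracted by $f'$. In particular $x_3$ is dominant.

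Let $V\to X$ be the normalization of $X$ in the algebraic closure of $\C(X)$ in $\C(Z_3)$. Since $Z_3$ is normal, $x_3$ factors through $V$. Restricting to the locus $e_3=0$ gives a dominant rational map from $Z_2$ to $V$ over $X$. So $V\to X$ is also unramified along every curve not contracted by $f'$.

Next, choose a smooth projective model $\overline Z_2$ of $Z_2$ on which $x_2$ is a morphism. Choose a dense open set $U_1\subseteq U$ over which $f\circ x_2$ is smooth. Up to birational equivalence, $x_3$ is the composite
\[
\overline Z_2\times_{U_1}E\longrightarrow\overline Z_2\times_{U_1}X_{U_1}\longrightarrow X_{U_1},\qquad (z,e)\mapsto x_2(z)+Ne.
\]
The first map is finite \'etale, and the second is smooth and proper. The Stein factorization of the composite is therefore \'etale. Hence $V\to X$ is unramified along every curve not contracted by $f$.

By Lemma \ref{lem:contracted} and purity of the branch locus, $V\to X$ is \'etale over $X\setminus D$. Our hypothesis gives $V=X$, as required.
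\end{proof}

Now specialize, and give real functions on $X(\F_q)$ the inner product of the uniform probability measure. For $x$ with $t=f(x)\in U(\F_q)$, define
\[
\Pi u(x)=\frac1{|E_t(\F_q)|}\sum_{e\in E_t(\F_q)}u(x+Ne),
\]
and put $\Pi u(x)=0$ elsewhere. This is an orthogonal projection, and so is the operator $\Pi_nu=\big(\Pi(u\circ\tau_2^{-n})\big)\circ\tau_2^n$.

\begin{lemma}\label{lem:orthogonal}
Fix integers $m,m'$ with $m'-m\geq n_0$. For all good specializations and all $u$ with mean zero and $|u|\leq1$, we have $\langle\Pi_mu,\Pi_{m'}u\rangle=O(q^{-1/4})$.
\end{lemma}
\begin{proof}
After conjugating, we may take $m=0$ and $m'=n$. By the Hasse bound,
\[
\langle\Pi\Pi_n\Pi u,u\rangle=\frac1{q^3|X(\F_q)|}\sum_{z\in Z(\F_q)}u(x_0)u(x_3)+O(q^{-1/2}).
\]
By Lemma \ref{lem:paths} and the Weil bound, the fibers of $Z$ above a dense open subset of $X\times X$ have $q+O(\sqrt q)$ points. The rest of $Z$ has $O(q^4)$ points, and the rest of $X\times X$ has $O(q^3)$. The sum over $z$ is thus $q(\sum_xu(x))^2+O(q^{9/2})=O(q^{9/2})$. Therefore $\|\Pi_n\Pi u\|^2=O(q^{-1/2})$, and $|\langle\Pi u,\Pi_nu\rangle|=|\langle\Pi_n\Pi u,u\rangle|\leq\|\Pi_n\Pi u\|$.
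\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Take $c=\delta/2$. Suppose that $S$ has density $\mu\in[\varepsilon,1-\varepsilon]$ and that $e(S,S^c)<cq$. Put $u=1_S-\mu$, so that $\varepsilon\leq|u|\leq1$ everywhere.

On each fiber $X_t(\F_q)$ with $t\in U(\F_q)$, decompose $S$ into maximal arithmetic progressions with difference $P_t$. A progression which is not a full cycle has a last point, and this point contributes an edge to $e(S,S^c)$. So fewer than $\delta q/2$ fibers contain such a progression. By Theorem \ref{thm:index}, there remain at least $\delta q/2$ fibers on which $S$ is invariant under $P_t$ and $NE_t(\F_q)\subseteq\langle P_t\rangle$. On these fibers $\Pi u=u$. Hence $\|\Pi u\|^2\geq\delta\varepsilon^2/3$.

Fix $J>8/(\delta\varepsilon^2)$, and put $v_j=\Pi_{jn_0}u$ for $1\leq j\leq J$. Since $|S\,\triangle\,\tau_2^nS|\leq2n\,e(S,S^c)$, we have $\|u\circ\tau_2^{-jn_0}-u\|=o(1)$. Thus $\|v_j\|^2\geq\delta\varepsilon^2/4$, and $s=\sum_j\|v_j\|^2$ exceeds $2$. On the other hand, Lemma \ref{lem:orthogonal} gives
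\[
s=\Big\langle\sum_jv_j,u\Big\rangle\leq\Big\|\sum_jv_j\Big\|=(s+o(1))^{1/2}.
\]
So $s\leq1+o(1)$, a contradiction.

For the last assertion, take $\varepsilon<1/3$. Every union of orbits has density less than $\varepsilon$ or greater than $1-\varepsilon$. Adding the orbits one at a time, we find one of density greater than $1-2\varepsilon>\varepsilon$. Its density is then greater than $1-\varepsilon$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:smooth}}
Uniformity in the surface comes from noetherian induction. Let $T$ be a scheme of finite type over $\Z$, and consider a property of its points over finite fields. Suppose that, for every integral locally closed subscheme $\Spec R\subseteq T$ of characteristic zero, the property holds for all good specializations of $R$. Then it holds for every point of $T(\F_q)$ once $p$ is large. Indeed, we can repeatedly remove a non-empty open set on which it holds, until what remains lies above finitely many primes.

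Fix $\varepsilon$. After permuting the coordinates, we may assume that $f_1$ is non-isotrivial. Let $T\subseteq\PP^{26}_{\Z[1/6]}$ parametrize the smooth non-degenerate Wehler surfaces with this property. This is an open subscheme, since non-isotriviality says that the invariants $c_4^3$ and $\operatorname{disc}$ of the fiber are linearly independent forms in $t$. At a point of $T$ of characteristic zero, the surface is a K3 surface and so is simply connected. The set $D$ is empty, and Lemma \ref{lem:translation} provides $\tau_1,\tau_2\in G$. Theorem \ref{thm:main} and noetherian induction complete the proof. \qed

\subsection{Proof of Theorem \ref{thm:Wk}}
Suppose first that $k^4\neq256$. In characteristic zero, Lemmas \ref{lem:translation}, \ref{lem:cover} and \ref{lem:Wk} show that the minimal resolution of $W_k$ satisfies the hypotheses of Theorem \ref{thm:main}. Resolving the nodes changes only $O(q)$ points. Noetherian induction over the parameter $k$ gives a $G$-orbit of size $q^2+o(q^2)$, uniformly as $p\to\infty$.

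Suppose now that $k^4=256$. Scaling the coordinates by a fourth root of unity in $\F_q$ preserves $\widehat G$ and reduces us to $k=4$. Choose $c_1,c_2\in\F_q$ with $c_1^2+c_2^2=-1$. Let $S_+$ and $S_-$ be the sets of points where the function $h$ of Section \ref{sec:wehler} is a non-zero square and a non-square, respectively. Apply Lemma \ref{lem:double}, Theorem \ref{thm:main} and noetherian induction over
\[
\Spec\Z[c_1,c_2,\lambda^{\pm1}]/(c_1^2+c_2^2+1).
\]
Take $\lambda\in\F_q^\times$ to be a square and then a non-square. Up to $O(q)$ points, $X_\lambda(\F_q)$ maps two-to-one onto $S_+$ and $S_-$ respectively. So each of $S_\pm$ has size $q^2/2+o(q^2)$, and all but $o(q^2)$ of its points lie in a single $G$-orbit. It remains to decide when $\widehat G$ joins these two orbits.

If $q\equiv3\pmod4$, the first identity in \eqref{eq:h} shows that $\sigma_1$ exchanges $S_+$ and $S_-$, up to $O(q)$ points.

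If $q\equiv5\pmod8$, then $i\in\F_q$ is a non-square. By the second identity in \eqref{eq:h}, $h$ is a constant multiple of $A-iB$ modulo squares. Exchanging $y$ and $z$ sends $A-iB$ to $-i(A+iB)$, and the product of these two functions is $iw^2$. So this transposition exchanges $S_+$ and $S_-$, up to $O(q)$ points. In both cases we obtain (b).

If $q\equiv1\pmod8$, O'Dorney's theorem \cite{OD} states that $W_4(\F_q)$ is the union of two disjoint $\widehat G$-invariant sets of size $q^2/2+O(q^{3/2})$. Our two orbits therefore remain distinct under $\widehat G$, which proves (a). \qed

\end{document}
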